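\documentclass[11pt]{article}
\usepackage[colorlinks=false]{hyperref}
\usepackage{amsfonts, amsmath, amssymb, amsthm}
\usepackage[T1]{fontenc}
\usepackage{enumitem}

\title{Proof of Bang's affine plank conjecture for three planks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}{Conjecture}
\newtheorem{remark}{Remark}

\newcommand{\abs}[1]{\left\lvert {#1}\right\rvert}
\newcommand{\ip}[2]{\left\langle #1, #2\right\rangle}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\conv}{conv}

\begin{document}

\maketitle

\begin{abstract}
  Bang conjectured in 1951 that the relative widths of planks covering a convex
  body add up to at least $1$. For bodies without a center of symmetry, the
  conjecture has been open already for three planks in the plane. We prove it
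  for three planks in every dimension, and more generally for three arbitrary
  convex sets, measured by their relative inradii. For any number of planks and
  any convex body, we prove the geometric-mean form of the conjecture with the
  sharp constant.
\end{abstract}

\section{Introduction}\label{intro}

A \emph{plank} is the closed region between two parallel hyperplanes in $\R^d$.
Its \emph{relative width} with respect to a convex body $K$ is its width
divided by the width of the narrowest parallel plank containing $K$. Having
solved Tarski's plank problem, Bang~\cite{Bang51} proposed the following affine
invariant strengthening.

\begin{quote}
  \textbf{Bang's affine plank conjecture.} If finitely many planks cover a
  convex body, then their relative widths add up to at least $1$.
\end{quote}

Ball~\cite{Ball} proved the conjecture for centrally symmetric bodies. His
proof, like the proof of Fejes T\'oth's zone conjecture by Jiang and
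Polyanskii~\cite{JP}, builds on Bang's idea of maximizing a quadratic function
over a set of signed sums. Without symmetry, this idea has not produced the
sharp constant. Bakaev and Yehudayoff~\cite{BY} recently used it to obtain the
lower bound $2/(1+\sqrt d)$.

For general bodies, the conjecture has been known for two planks since the
1950s~\cite{Bang53}, and it also holds for planks in two
directions~\cite{Gardner, AKP}. The next case has remained open, even in the
plane (see the survey~\cite{Verreault}). Hunter~\cite{Hunter} studied three
planks covering a triangle, and Lassak~\cite{Lassak} obtained weaker
inequalities for a version of the problem about parallelepipeds inscribed in a
three-dimensional body. Gardner~\cite{Gardner} showed that the natural approach
through a measure with uniform marginals fails for three directions.

We settle the case of three planks, and our argument does not need the covering
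sets to be planks. The \emph{relative inradius} $r_K(C)$ of a convex set $C$ is
the supremum of all $\lambda \ge 0$ such that $C$ contains a translate of
$\lambda K$, with $r_K(\emptyset) := 0$. The relative inradius of a plank is its
relative width.

\begin{theorem}\label{main}
  If a convex body $K \subset \R^d$ is covered by convex sets $C_1, C_2, C_3$,
  then
  \[
    r_K(C_1) + r_K(C_2) + r_K(C_3) \ge 1.
  \]
  In particular, the affine plank conjecture holds for three planks in every
  dimension.
\end{theorem}

\begin{remark}
  The inequality $\sum_i r_K(C_i) \ge 1$ was proved by Kadets~\cite{Kadets} for
  coverings of a Euclidean ball. For general $K$, A.~Bezdek and
  K.~Bezdek~\cite{BB} treated partitions by successive hyperplane cuts, and
  Akopyan and Karasev~\cite{AK} treated convex partitions in the plane and the
  so-called inductive partitions and coverings in higher dimensions.
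  Theorem~\ref{main} puts no restriction on $K$ or on the way the sets overlap.
\end{remark}

We do not prove the conjecture for four or more planks. The method does,
however, give two sharp results in which the number of planks is arbitrary. For
an affine function $f$, write $w_K(f) := \max_K f - \min_K f$. In the form used
by Ball, the conjecture says that for nonconstant affine functions $f_1, \dots,
f_n$ and positive weights $\theta_1, \dots, \theta_n$ with sum $1$, there is a
point $x \in K$ at which each of the ratios
\begin{equation}\label{ratios}
  \frac{2\abs{f_j(x)}}{\theta_j\, w_K(f_j)}, \qquad j \in [n],
\end{equation}
is at least $1$. We prove this for the weighted geometric mean of the ratios.

\begin{theorem}\label{mean}
  Let $K \subset \R^d$ be a convex body, let $f_1, \dots, f_n$ be affine
  functions, and let $\theta_1, \dots, \theta_n > 0$ have sum $1$. Then
  \[
    \max_{x \in K} \prod_{j=1}^n \abs{f_j(x)}^{\theta_j} \ge
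    \prod_{j=1}^n \left(\frac{\theta_j\, w_K(f_j)}{2}\right)^{\theta_j}.
  \]
\end{theorem}

The coordinate functions on the standard cross-polytope give equality for every
choice of weights. For symmetric $K$, Theorem~\ref{mean} follows from Ball's
theorem; see R\'ev\'esz and Sarantopoulos~\cite{RS} for this connection between
planks and products of linear forms.

Our last theorem concerns a box whose vertices lie on the boundary of $K$. The
planks bounded by opposite facets of such a box cover $K$ (see the proof of
Corollary~\ref{lassak}), so the conjecture predicts an inequality for its
sides. We confirm the prediction when $K$ is a cross-polytope, not necessarily
symmetric, that has one vertex of the box inside each facet in the natural way.

\begin{theorem}\label{cross}
  Let $K \subset \R^n$ be a polytope with $2n$ vertices $v_1^\pm, \dots,
  v_n^\pm$ whose facets are the simplices $F_s := \conv\{v_1^{s_1}, \dots,
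  v_n^{s_n}\}$, $s \in \{\pm\}^n$. Let $Q = \prod_j [q_j^-, q_j^+]$ be a box
  whose vertex $q^s := (q_1^{s_1}, \dots, q_n^{s_n})$ lies in the relative
  interior of $F_s$ for every $s$. Then
  \[
    \sum_{j=1}^n \frac{q_j^+ - q_j^-}{w_K(x_j)} \ge 1.
  \]
\end{theorem}

Theorem~\ref{main} is proved in Section~\ref{sec_main}, and
Theorems~\ref{mean} and~\ref{cross} in Section~\ref{sec_many}.
Section~\ref{corollaries} collects some consequences, including Lassak's
conjecture and the case of three cuts in Davenport's problem. In
Section~\ref{open} we explain where the argument stops.

\section{Proof of Theorem~\ref{main}}\label{sec_main}

Instead of constructing an uncovered point, we work with the hyperplanes that
certify that there is none. The proof has three steps.
\begin{enumerate}[noitemsep]
  \item For every way of leaving all three sets, we separate $K$ from the
  corresponding corner by a linear inequality.
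  \item We add these inequalities so that one set at a time drops out, as in
  Fourier--Motzkin elimination. This bounds the widths of the parts of $K$ that
  lie beyond the sides of each set.
  \item We estimate a weighted sum of the reciprocals of these bounds from
  below by the Cauchy--Schwarz inequality, and from above by a Gram
  determinant.
\end{enumerate}

Throughout the section, $K$ is fixed. For $0 < r < 1$, a finite family
$(g_\sigma)_{\sigma \in S}$ of affine functions is called an \emph{$r$-family}
if the maxima $b_\sigma := \max_K g_\sigma$ are positive, and
\begin{equation}\label{family}
  \sum_{\sigma} b_\sigma = 1 - r, \qquad
  \sum_{\sigma} g_\sigma \ge -r \text{ on } K.
\end{equation}
For example, if $f$ maps $K$ onto $[0,1]$ and $0 < t < t + r < 1$, then $t - f$
and $f - t - r$ form an $r$-family, which describes the plank $\{t \le f \le t
+ r\}$. The first lemma provides such a description for any convex set.

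\begin{lemma}\label{certificate}
  Let $C$ be a nonempty compact convex subset of $K$, and let $r_K(C) < r < 1$.
  Then there is an $r$-family all of whose members are negative on $C$.
\end{lemma}

\begin{proof}
  Denote the support functions by $h_C$ and $h_K$. No translate of $rK$ lies in
  $C$, so the system
  \[
    \ip{u}{x} \le h_C(u) - r h_K(u), \qquad u \ne 0,
  \]
  has no solution $x$. The inequalities with $u = \pm e_i$ define a compact
  set, hence some finite subsystem has no solution. By Farkas' lemma, there are
  finitely many nonzero vectors $u_\sigma$ such that $\sum u_\sigma = 0$ and
  $\sum h_C(u_\sigma) < r \sum h_K(u_\sigma)$. Since $K$ has an interior point,
  $\sum h_K(u_\sigma)$ is positive, and we scale the vectors to make it $1$.
  Choose $t \in (0,1)$ with $(1-t)\sum h_C(u_\sigma) + t = r$, and set
  \[
    g_\sigma(x) := \ip{u_\sigma}{x} - (1-t) h_C(u_\sigma) - t h_K(u_\sigma).
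  \]
  These functions add up to $-r$. Their maxima $(1-t)(h_K(u_\sigma) -
  h_C(u_\sigma))$ on $K$ are nonnegative and add up to $1 - r$. Discard the
  functions whose maximum is $0$. They are nonpositive on $K$, so the remaining
  ones satisfy \eqref{family}. On $C$, each remaining function is at most
  $-t(h_K(u_\sigma) - h_C(u_\sigma)) < 0$.
\end{proof}

The second lemma is classical. It is Minkowski's inequality with exponent $-1$,
also known as the series--parallel inequality for resistors~\cite{Lehman}.

\begin{lemma}\label{series}
  For every matrix $(R_{\sigma\rho})$ with positive entries,
  \[
    \Bigg(\sum_\sigma \frac{1}{\sum_\rho R_{\sigma\rho}}\Bigg)
    \Bigg(\sum_\rho \frac{1}{\sum_\sigma R_{\sigma\rho}^{-1}}\Bigg) \le 1.
  \]
\end{lemma}

\begin{proof}
  Write the two factors as $U = \sum u_\sigma$ and $V = \sum v_\rho$, term by
  term. By the Cauchy--Schwarz inequality,
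  \[
    (UV)^2 = \Big(\sum_{\sigma,\rho} u_\sigma v_\rho\Big)^2 \le
    \Big(\sum_{\sigma,\rho} u_\sigma^2 R_{\sigma\rho}\Big)
    \Big(\sum_{\sigma,\rho} v_\rho^2 R_{\sigma\rho}^{-1}\Big) = UV. \qedhere
  \]
\end{proof}

The third lemma is the main new ingredient.

\begin{lemma}\label{gram}
  Let $(g_\sigma)_{\sigma \in S}$ be an $r$-family with maxima $b_\sigma$, and
  let $(g'_\tau)_{\tau \in S'}$ be an $r'$-family with maxima $b'_\tau$.
  Suppose that positive numbers $a_{\sigma\tau}, a'_{\sigma\tau}$ satisfy
  \begin{equation}\label{lines}
    \frac{g_\sigma}{a_{\sigma\tau}} + \frac{g'_\tau}{a'_{\sigma\tau}} \le 1
    \text{ on } K \quad\text{for all } \sigma \in S,\ \tau \in S'.
  \end{equation}
  Set $A_\tau := r + \sum_\sigma a_{\sigma\tau}$ and $A'_\sigma := r' +
  \sum_\tau a'_{\sigma\tau}$. Then
  \[
    \sum_\tau \frac{b'_\tau}{A_\tau} + \sum_\sigma \frac{b_\sigma}{A'_\sigma}
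    \le 2.
  \]
\end{lemma}

\begin{proof}
  Put
  \[
    \zeta_{\sigma\tau} := \frac{b_\sigma}{a_{\sigma\tau}} +
    \frac{b'_\tau}{a'_{\sigma\tau}} - 1.
  \]
  If $\zeta_{\sigma\tau} < 0$, multiply both $a_{\sigma\tau}$ and
  $a'_{\sigma\tau}$ by $1 + \zeta_{\sigma\tau} \in (0,1)$. This preserves
  \eqref{lines}, because $g_\sigma \le b_\sigma$ and $g'_\tau \le b'_\tau$, and
  it increases the sum to be estimated. Thus we may assume that
  $\zeta_{\sigma\tau} \ge 0$ for all $\sigma, \tau$.

  Let $x \in K$ maximize $g'_\tau$. At this point, \eqref{lines} reads
  $a_{\sigma\tau}\zeta_{\sigma\tau} \le b_\sigma - g_\sigma(x)$. Summing over
  $\sigma$ and using \eqref{family}, we get the first of the two symmetric
  inequalities
  \[
    \delta_\tau := 1 - \sum_\sigma a_{\sigma\tau}\zeta_{\sigma\tau} \ge 0,
    \qquad
    \delta'_\sigma := 1 - \sum_\tau a'_{\sigma\tau}\zeta_{\sigma\tau} \ge 0.
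  \]
  Substituting the definition of $\zeta_{\sigma\tau}$, and using $\sum b_\sigma
  = 1 - r$ and $\sum b'_\tau = 1 - r'$, we find
  \begin{equation}\label{identities}
    A_\tau = b'_\tau \sum_\sigma \frac{a_{\sigma\tau}}{a'_{\sigma\tau}} +
    \delta_\tau, \qquad
    A'_\sigma = b_\sigma \sum_\tau \frac{a'_{\sigma\tau}}{a_{\sigma\tau}} +
    \delta'_\sigma.
  \end{equation}

  Denote $\xi_\tau := b'_\tau / A_\tau$, $\eta_\sigma := b_\sigma / A'_\sigma$,
  $X := \sum \xi_\tau$ and $Y := \sum \eta_\sigma$. We have to show that $X + Y
  \le 2$. Consider three vectors $\mathbf{x}, \mathbf{y}, \mathbf{z} \in \R^{S
  \times S'} \oplus \R^{S'} \oplus \R^{S}$ with the following coordinates:
  \[
    \renewcommand{\arraystretch}{1.5}
    \begin{array}{c|ccc}
      & (\sigma,\tau) & \tau & \sigma \\ \hline
      \mathbf{x} & \xi_\tau \sqrt{a_{\sigma\tau}/a'_{\sigma\tau}}
        & \xi_\tau \sqrt{\delta_\tau / b'_\tau} & 0 \\
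      \mathbf{y} & \eta_\sigma \sqrt{a'_{\sigma\tau}/a_{\sigma\tau}}
        & 0 & \eta_\sigma \sqrt{\delta'_\sigma / b_\sigma} \\
      \mathbf{z} & \zeta_{\sigma\tau} \sqrt{a_{\sigma\tau}a'_{\sigma\tau}}
        & \sqrt{b'_\tau \delta_\tau} & \sqrt{b_\sigma \delta'_\sigma}
    \end{array}
  \]
  By \eqref{identities}, $\abs{\mathbf{x}}^2 = \sum \xi_\tau^2 A_\tau / b'_\tau
  = X$, and likewise $\abs{\mathbf{y}}^2 = Y$. Clearly
  $\ip{\mathbf{x}}{\mathbf{y}} = XY$. The definitions of $\delta_\tau$ and
  $\delta'_\sigma$ give $\ip{\mathbf{x}}{\mathbf{z}} = X$ and
  $\ip{\mathbf{y}}{\mathbf{z}} = Y$. Finally, $0 \le \zeta_{\sigma\tau} \le
  b_\sigma/a_{\sigma\tau} + b'_\tau/a'_{\sigma\tau}$ implies
  \[
    \sum_{\sigma,\tau} \zeta_{\sigma\tau}^2 a_{\sigma\tau}a'_{\sigma\tau}
    \le \sum_{\sigma,\tau} \zeta_{\sigma\tau}
      \left(b_\sigma a'_{\sigma\tau} + b'_\tau a_{\sigma\tau}\right)
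    = \sum_\sigma b_\sigma(1 - \delta'_\sigma) +
      \sum_\tau b'_\tau(1 - \delta_\tau),
  \]
  and so $N := \abs{\mathbf{z}}^2 \le \sum b_\sigma + \sum b'_\tau < 2$.

  The Cauchy--Schwarz inequality for $\mathbf{x}$ and $\mathbf{y}$ gives $XY
  \le 1$. The Gram determinant of the three vectors is nonnegative:
  \[
    0 \le \det\begin{pmatrix} X & XY & X \\ XY & Y & Y \\ X & Y & N
    \end{pmatrix} = XY\big(N(1 - XY) + 2XY - X - Y\big).
  \]
  Since $XY > 0$, we conclude that $X + Y \le N(1 - XY) + 2XY \le 2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
  Replace each $C_j$ by the closure of $C_j \cap K$, or by a point of $K$ if
  this intersection is empty. The relative inradii do not increase. Suppose
  that their sum is less than $1$, and choose $r_j > r_K(C_j)$ with $r_1 + r_2
  + r_3 < 1$. By Lemma~\ref{certificate}, there is an $r_j$-family
  $(g_{j\sigma})_{\sigma \in S_j}$ that is negative on $C_j$. Denote its maxima
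  by $b_{j\sigma}$.

  Fix $s \in S_1 \times S_2 \times S_3$. Since the sets cover $K$, the image of
  $K$ under the map $(g_{1s_1}, g_{2s_2}, g_{3s_3})$ is a compact convex set
  disjoint from $[0,\infty)^3$. Strict separation gives $y^s \in [0,\infty)^3$
  with
  \begin{equation}\label{separation}
    y^s_1 g_{1s_1} + y^s_2 g_{2s_2} + y^s_3 g_{3s_3} < 0 \text{ on } K.
  \end{equation}
  After a small perturbation, all coordinates of $y^s$ are positive.

  Let $(j,k,l)$ be any ordering of $\{1,2,3\}$, and write $(s_j, s_k, s_l) =
  (\sigma, \tau, \rho)$. Divide \eqref{separation} by $y^s_l$ and sum over
  $\rho \in S_l$. Because $\sum_\rho g_{l\rho} \ge -r_l$ on $K$, we obtain
  \begin{equation}\label{eliminated}
    \Big(\sum_\rho \frac{y^s_j}{y^s_l}\Big) g_{j\sigma} +
    \Big(\sum_\rho \frac{y^s_k}{y^s_l}\Big) g_{k\tau} \le r_l \text{ on } K.
  \end{equation}
  For $\tau \in S_k$, define
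  \[
    T_{j|k\tau} := \sum_{\sigma} \Big(\sum_{\rho}
    \frac{y^s_j}{y^s_l}\Big)^{-1}, \qquad
    W_{j|k\tau} := r_j + r_l\, T_{j|k\tau}.
  \]
  After division by $r_l$, \eqref{eliminated} takes the form \eqref{lines},
  with $A_\tau = W_{j|k\tau}$ and $A'_\sigma = W_{k|j\sigma}$. Hence
  Lemma~\ref{gram} gives
  \begin{equation}\label{upper}
    \sum_{\tau \in S_k} \frac{b_{k\tau}}{W_{j|k\tau}} +
    \sum_{\sigma \in S_j} \frac{b_{j\sigma}}{W_{k|j\sigma}} \le 2
    \quad\text{for all } j \ne k.
  \end{equation}

  Now fix $k$ and $\tau$. Lemma~\ref{series} with $R_{\sigma\rho} = y^s_j /
  y^s_l$ says that $T_{j|k\tau} T_{l|k\tau} \le 1$. Therefore $t := r_l
  T_{j|k\tau}/r_j$ and $t' := r_j T_{l|k\tau}/r_l$ satisfy $tt' \le 1$, which
  is equivalent to $\frac{1}{1+t} + \frac{1}{1+t'} \ge 1$. In other words,
  \begin{equation}\label{lower}
    \sum_{j \ne k} \frac{r_j}{W_{j|k\tau}} \ge 1
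    \quad\text{for all } k \text{ and } \tau \in S_k.
  \end{equation}

  Multiply \eqref{lower} by $r_k b_{k\tau}$, sum over $k$ and $\tau$, and apply
  \eqref{upper}:
  \begin{equation}\label{final}
    \sum_k r_k(1 - r_k) \le \sum_{j < k} r_j r_k
    \Bigg(\sum_{\tau} \frac{b_{k\tau}}{W_{j|k\tau}} +
    \sum_{\sigma} \frac{b_{j\sigma}}{W_{k|j\sigma}}\Bigg)
    \le 2\sum_{j < k} r_j r_k.
  \end{equation}
  Thus $\sum r_k \le (\sum r_k)^2$, which contradicts $0 < \sum r_k < 1$.
\end{proof}

\begin{remark}
  In the case of planks, $W_{j|k\tau}$ bounds from above the width of $K \cap
  \{g_{k\tau} \ge 0\}$ across the $j$th plank, relative to the width of $K$.
  This part of $K$ is covered by the two planks other than the $k$th, so
  \eqref{lower} is a refinement of the theorem on two planks.
\end{remark}

\section{Proofs of Theorems~\ref{mean} and~\ref{cross}}\label{sec_many}

With more functions, the result of the elimination depends on the order in
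which it is carried out. In the proof of Theorem~\ref{mean} we average over all
orders. On a logarithmic scale, the errors caused by exchanging two consecutive
steps cancel in pairs.

\begin{proof}[Proof of Theorem~\ref{mean}]
  Take any $M > \max_K \prod_j (\abs{f_j}/\theta_j)^{\theta_j}$. It suffices to
  show that $\prod_j (w_K(f_j)/2)^{\theta_j} \le M$. Consider the convex set
  \[
    L := \Big\{y \in \R^n : \sum_j y_j f_j \le M \text{ on } K\Big\}.
  \]
  For $s \in \{\pm\}^n$, the closed convex set
  \[
    D_s := \Big\{u \in \R^n : s_j u_j > 0 \text{ for all } j,\
    \prod_j (\abs{u_j}/\theta_j)^{\theta_j} \ge M\Big\}
  \]
  is disjoint from the image of $K$ under $(f_1, \dots, f_n)$. Hence some $y^s$
  satisfies $\max_K \sum_j y^s_j f_j < \inf_{u \in D_s}\ip{y^s}{u}$.
  Necessarily $s_j y^s_j \ge 0$ for all $j$. After adding a small positive
  multiple of $s$ and scaling, we may assume that $s_j y^s_j > 0$ for all $j$
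  and $\prod_j \abs{y^s_j}^{\theta_j} = 1$. The point with coordinates
  $M\theta_j / y^s_j$ belongs to $D_s$, so the infimum is at most $M$.
  Therefore $y^s \in L$.

  For $G \in \{+,-,0\}^n$, let $I = I(G)$ be the set of its zero positions, and
  let $\theta_I := \sum_{k \in I}\theta_k$. For $k \in I$ and $\tau \in
  \{\pm\}$, let $G^{k\tau}$ be obtained from $G$ by putting $\tau$ in position
  $k$. By induction on $\abs{I}$, we define a vector $z(G) \in L$ whose sign
  pattern is $G$. If $I$ is empty, then $z(G) := y^G$. Otherwise, for $k \in I$
  set
  \[
    m_k(G) := \Bigg(\sum_{\tau} \frac{1}{\abs{z_k(G^{k\tau})}}\Bigg)^{-1},
    \qquad
    \pi_{k\tau}(G) := \frac{m_k(G)}{\abs{z_k(G^{k\tau})}},
  \]
  and let
  \begin{equation}\label{recursion}
    z(G) := \sum_{k \in I} \frac{\theta_k}{\theta_I}
    \sum_\tau \pi_{k\tau}(G)\, z(G^{k\tau}).
  \end{equation}
  This is a convex combination, and the $k$th coordinate of the $k$th inner sum
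  is $m_k(G) - m_k(G) = 0$. Thus $z(G)$ lies in $L$ and has the required signs.

  Define
  \[
    V(G) := \sum_{k \in I} \theta_k \log\big(2m_k(G)\big) +
    \sum_{i \notin I} \theta_i \log\abs{z_i(G)}.
  \]
  Fix $G$ with $I \neq \emptyset$, and abbreviate $\pi_{k\tau} :=
  \pi_{k\tau}(G)$. We claim that
  \begin{equation}\label{monotone}
    \sum_{k \in I}\sum_\tau \theta_k \pi_{k\tau} V(G^{k\tau}) \le
    \theta_I V(G).
  \end{equation}
  We split the terms of $V(G^{k\tau})$ into three groups according to their
  index.

  By \eqref{recursion} and the concavity of the logarithm, the indices outside
  $I$ contribute at most $\theta_I \sum_{i \notin I} \theta_i
  \log\abs{z_i(G)}$ to the left hand side of \eqref{monotone}.

  The entropy of a distribution on two points is at most $\log 2$, so the index
  $k$ contributes
  \[
    \sum_{k \in I} \theta_k^2 \sum_\tau \pi_{k\tau}
    \log\frac{m_k(G)}{\pi_{k\tau}} \le
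    \sum_{k \in I} \theta_k^2 \log\big(2m_k(G)\big).
  \]

  It remains to show that the indices in $I \setminus \{k\}$ contribute at most
  $\sum_{j \in I} \theta_j(\theta_I - \theta_j)\log(2m_j(G))$. After renaming
  the indices and cancelling $\log 2$, this becomes
  \begin{equation}\label{pairs}
    \sum_{\substack{j,k \in I \\ j \ne k}} \sum_\sigma
    \theta_j\theta_k \pi_{j\sigma} \log m_k(G^{j\sigma}) \le
    \sum_{j \in I} \theta_j(\theta_I - \theta_j) \log m_j(G).
  \end{equation}
  Both sides vanish if $\abs{I} = 1$, so let $\abs{I} \ge 2$. For distinct $j,
  k \in I$, put
  \[
    R_{j\sigma,k\tau} := \frac{\pi_{j\sigma}\abs{z_j(H)}}
    {\pi_{k\tau}\abs{z_k(H)}}, \quad\text{where }
    H := (G^{j\sigma})^{k\tau} = (G^{k\tau})^{j\sigma}.
  \]
  Applying \eqref{recursion} to $G^{j\sigma}$, we get
  \[
    m_j(G) = \pi_{j\sigma}\abs{z_j(G^{j\sigma})} =
    \sum_{k \in I \setminus\{j\}}\sum_\tau
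    \frac{\theta_k\pi_{k\tau}}{\theta_I - \theta_j}\,
    m_k(G^{j\sigma})\, R_{j\sigma,k\tau}.
  \]
  The fractions on the right add up to $1$, so Jensen's inequality gives
  \[
    (\theta_I - \theta_j)\log m_j(G) \ge
    \sum_{k \in I \setminus\{j\}}\sum_\tau \theta_k\pi_{k\tau}
    \left(\log m_k(G^{j\sigma}) + \log R_{j\sigma,k\tau}\right).
  \]
  Multiply by $\theta_j\pi_{j\sigma}$ and sum over $j$ and $\sigma$. The terms
  with $\log R$ cancel, because $R_{j\sigma,k\tau} R_{k\tau,j\sigma} = 1$. This
  proves \eqref{pairs}, and with it \eqref{monotone}.

  Since $V(G) = 0$ when $I(G)$ is empty, \eqref{monotone} shows by induction
  that $V \ge 0$. For the zero pattern $O$, this means that $\prod_j
  (2m_j(O))^{\theta_j} \ge 1$. The vector $z(O^{j\sigma}) \in L$ is a positive
  multiple of $\sigma e_j$, so $\sigma f_j \le M/\abs{z_j(O^{j\sigma})}$ on
  $K$. Adding these bounds for $\sigma = \pm$ yields $w_K(f_j) \le M/m_j(O)$.
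  Therefore $\prod_j (w_K(f_j)/2)^{\theta_j} \le M$.
\end{proof}

In the setting of Theorem~\ref{cross}, every order of elimination produces the
same inequalities, and the computation \eqref{final} becomes an induction step.

\begin{proof}[Proof of Theorem~\ref{cross}]
  Scale the coordinates so that $w_K(x_j) = 1$ for all $j$. Set $r_j := q_j^+ -
  q_j^-$ and $g_{j\sigma}(x) := \sigma(x_j - q_j^\sigma)$, so that $g_{j+} +
  g_{j-} = -r_j$. The facet $F_s$ contains $q^s$ and no other vertex of $Q$.
  Hence it is given by an inequality $\sum_j y^s_j g_{js_j} \le 0$ with all
  $y^s_j > 0$. In particular, the planks $\{q_j^- \le x_j \le q_j^+\}$ cover
  $K$, and for $n \le 3$ we are done by Theorem~\ref{main}. Let $n \ge 4$, and
  assume the theorem for $n - 1$.

  Fix the signs $s_j$ for $j$ in a nonempty proper subset $J \subset [n]$.
  Eliminating the other indices one at a time, as in \eqref{eliminated}, we
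  obtain an inequality
  \[
    \sum_{j \in J} \alpha_j g_{js_j} \le 1 \text{ on } K, \qquad \alpha_j > 0.
  \]
  It is a combination, with positive coefficients, of all the facet
  inequalities with the given signs on $J$. So equality holds exactly on the
  intersection of these facets, which is $\conv\{v_j^{s_j} : j \in J\}$.

  Taking $J = \{j\}$, we see that $v_j^\sigma$ is the unique maximizer of
  $g_{j\sigma}$ on $K$ and that the maximum $b_{j\sigma}$ is positive. Thus
  $(g_{j+}, g_{j-})$ is an $r_j$-family. Taking $J = \{j,k\}$, we get
  inequalities
  \begin{equation}\label{edge}
    g_{j\sigma}/a_{\sigma\tau} + g_{k\tau}/a'_{\sigma\tau} \le 1
  \end{equation}
  with equality at $v_j^\sigma$ and $v_k^\tau$.

  Let $K_{k\tau}$ be the section of the tangent cone of $K$ at $v_k^\tau$ by
  the hyperplane $\{g_{k\tau} = 0\}$. This is a vertex figure of $K$. Its
  vertices are the central projections of the points $v_j^\pm$, $j \ne k$, and
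  its facets are the sections of the cones over the facets $F_s$ with $s_k =
  \tau$. Together with the corresponding facet of $Q$, it satisfies the
  assumptions of the theorem in dimension $n - 1$. By induction, \eqref{lower}
  holds with $W_{j|k\tau} := w_{K_{k\tau}}(x_j)$.

  The inequality \eqref{edge} holds on the whole tangent cone, with equality on
  the ray through $v_j^\sigma$. Hence the maximum of $g_{j\sigma}$ on
  $K_{k\tau}$ is $a_{\sigma\tau}$, and $W_{j|k\tau} = r_j + \sum_\sigma
  a_{\sigma\tau}$. In the same way, $W_{k|j\sigma} = r_k + \sum_\tau
  a'_{\sigma\tau}$. Now Lemma~\ref{gram} gives \eqref{upper}, and \eqref{final}
  gives $\sum r_k \ge 1$.
\end{proof}

\section{Other corollaries}\label{corollaries}

We begin with the inequality conjectured in~\cite{Lassak}.

\begin{corollary}\label{lassak}
  Suppose that all vertices of a parallelepiped $Q$ lie on the boundary of a
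  convex body $K \subset \R^3$. Then the relative widths of the three planks
  bounded by opposite facets of $Q$ add up to at least $1$.
\end{corollary}

\begin{proof}
  If $x \in K$ lay outside all three planks, then a vertex of $Q$ would lie
  strictly between $x$ and an interior point of $Q$, and hence in the interior
  of $K$. So the planks cover $K$, and Theorem~\ref{main} applies.
\end{proof}

Alexander~\cite{Alexander} showed that the affine plank conjecture is
equivalent to the following statement, known as Davenport's problem: if $n$
hyperplanes cut a convex body $K$, then one of the closed pieces contains a
translate of $\frac{1}{n+1}K$.

\begin{corollary}
  If three hyperplanes cut a convex body $K \subset \R^d$, then one of the
  closed pieces contains a translate of $\frac14 K$.
\end{corollary}

\begin{proof}
  Let $0 < \lambda < 1/4$. For every $x \in (1-\lambda)K$ we have $x + \lambda
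  K \subset K$. The points $x$ for which $x + \lambda K$ meets a given
  hyperplane form a plank of relative width $\lambda/(1-\lambda) < 1/3$ with
  respect to $(1-\lambda)K$. By Theorem~\ref{main}, some translate of $\lambda
  K$ inside $K$ misses all three hyperplanes. Let $\lambda \to 1/4$ and use
  compactness.
\end{proof}

Theorem~\ref{main} can be iterated. If convex sets $C_1, C_2, C_3$ cover a
convex set $C$, then $r_K(C) \le \sum_i r_K(C_i)$, as one sees by applying the
theorem to the homothets of $K$ inside $C$. Hence the relative inradii add up
to at least $1$ in every covering obtained from $\{K\}$ by repeatedly replacing
a set with at most three convex sets that cover it. Here is an application to
coverings of unbounded size.

\begin{corollary}
  If closed convex sets $C_1, \dots, C_n$ cover a convex body $K$, and no point
  of $K$ belongs to three of them, then $\sum_i r_K(C_i) \ge 1$.
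\end{corollary}

\begin{proof}
  We use induction on $n$. We may assume that $n \ge 2$ and that the sets are
  nonempty subsets of $K$. Their nerve is a graph. By the nerve theorem, it is
  homotopy equivalent to $K$, so it is a tree. Choose a leaf, say $C_1$, which
  meets only $C_2$.

  The set $U := C_2 \cup \dots \cup C_n$ is convex. Otherwise there would be an
  open segment disjoint from $U$ with both ends in $U$. Its ends would lie in
  $U \cap C_1 \subset C_2$, and so the segment would lie in $C_2$, which is
  absurd. Theorem~\ref{main} now gives $r_K(C_1) + r_K(U) \ge 1$. The induction
  hypothesis, applied to the homothets of $K$ inside $U$, gives $r_K(U) \le
  \sum_{i \ge 2} r_K(C_i)$.
\end{proof}

\section{Concluding remarks}\label{open}

Lemma~\ref{gram} and the computation \eqref{final} work for any number of sets.
The restriction to three sets enters in the proof of \eqref{lower}. For each
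pair $j, k$, Lemma~\ref{gram} requires $W_{j|k\tau}$ and $W_{k|j\sigma}$ to
come from the same inequalities \eqref{lines}. With three sets, only one index
has to be eliminated, and \eqref{eliminated} serves both purposes. With four
sets there is a choice, and the choice that is best for $j$ need not be best
for $k$. We do not know how to reconcile the two outside the setting of
Theorem~\ref{cross}.

Theorem~\ref{mean} suggests another route to the full conjecture. It bounds the
weighted power mean of the ratios \eqref{ratios} with exponent $0$, whereas the
conjecture asks for the exponent $-\infty$. A natural intermediate goal is the
harmonic mean.

\begin{conjecture}
  Let $K$ be a convex body, let $f_1, \dots, f_n$ be nonconstant affine
  functions, and let $\theta_1, \dots, \theta_n > 0$ have sum $1$. Then there
  is $x \in K$ such that
  \[
    \sum_{j=1}^n \frac{\theta_j^2\, w_K(f_j)}{2\abs{f_j(x)}} \le 1.
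  \]
\end{conjecture}

Finally, the theorem on two planks extends to arbitrarily many planks in two
directions~\cite{Gardner, AKP}. It would be interesting to extend
Theorem~\ref{main} in the same way to planks in three directions.

\end{document}
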